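\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{asm}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\tht}{\theta}
\newcommand{\ex}{\mathrm e}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Oscillatory motions for arbitrary primaries]{Oscillatory motions in the planar restricted $(N+1)$-body problem with arbitrary periodic or quasi-periodic primaries}
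\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An oscillatory motion is unbounded but returns infinitely often to a bounded region. In restricted problems such motions have been constructed when the primaries follow explicit Keplerian orbits.

We prove that in the plane they exist for every number $N\ge2$ of primaries, all masses, and every collision-free periodic or quasi-periodic motion of the primaries. More generally the primaries may follow any bounded collision-free solution that satisfies a weak averaging condition. No formula for their motion, no symmetry and no non-degeneracy condition is needed. The exponentially small splitting at infinity is detected by rotating the massless body through a complex angle, and the angular momentum is controlled by a variational argument.
\end{abstract}

\maketitle

\section{Introduction}

Let $N\ge 2$ point masses $m_i>0$, the \emph{primaries}, move in the plane $\R^2\cong\C$ according to
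\begin{equation}\label{eq;N}
\ddot q_i=-\sum_{j\ne i}\frac{m_j(q_i-q_j)}{|q_i-q_j|^3},\qquad i=1,\dots,N.
\end{equation}
The \emph{restricted $(N+1)$-body problem} describes a further body of zero mass:
\begin{equation}\label{eq;R}
\ddot x=-\sum_{i=1}^N\frac{m_i(x-q_i(t))}{|x-q_i(t)|^3}.
\end{equation}
Suppose $q=(q_1,\dots,q_N)$ is bounded and collision-free. Following Chazy \cite{Chazy}, a solution of \eqref{eq;R} is called, as $t\to+\infty$,
\begin{itemize}
\item \textbf{hyperbolic} if $|x|\to\infty$ and $|\dot x|$ has a positive limit;
\item \textbf{parabolic} if $|x|\to\infty$ and $|\dot x|\to0$;
\item \textbf{bounded} if $\limsup|x|<\infty$;
\item \textbf{oscillatory} if $\limsup|x|=\infty$ and $\liminf|x|<\infty$.
\end{itemize}
The same terms are used for $t\to-\infty$.

Chen and Yu \cite{CY} recently proved a version of Marchal's lemma for \eqref{eq;R}. They deduced that hyperbolic and parabolic solutions exist for every such $q$, and they found bounded and bi-parabolic solutions when $q$ has reflection symmetries. None of this requires a formula for $q$; see also \cite{Yu}. The one class that their method does not reach is the oscillatory one, which they give as a reason for studying bi-parabolic solutions.

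The first oscillatory motions are due to Sitnikov \cite{Sit}, and Alekseev \cite{Ale} and Moser \cite{Mos} explained them by symbolic dynamics. For two primaries on circles they were found by Llibre and Sim\'o \cite{LS} for small mass ratios, and by Guardia, Mart\'in and Seara \cite{GMS} for all mass ratios. For two primaries on ellipses, small eccentricities were treated in \cite{GMSS} and all eccentricities in the recent preprint \cite{Ell}. Seara and Zhang \cite{SZ} studied a restricted four-body problem. Variational constructions appear in \cite{GK} for the circular problem and in \cite{PT} for the isosceles one, and \cite{GMPS} deals with three positive masses. As far as we know, all results on restricted problems concern primaries on explicit Keplerian orbits.

Our purpose is to remove this limitation. There are two difficulties.

First, one must show that a passage near the primaries can change the energy of a nearly parabolic orbit. For distant passages the change is exponentially small. It is usually computed from a Melnikov integral and the complex singularities of the parabola, as in \cite{GMS}, and this needs precise knowledge of $q$. We use the same singularities, but we keep the time real and let the orientation and the pericentre time of the parabola become complex. For suitable complex values the change of energy is no longer small. Its leading term is a generating series for the moments $\sum m_iq_i^k$, and for one of the two senses of rotation it is non-zero unless the primaries are at rest. Harmonic measure then gives a lower bound for real orbits.

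Second, the angular momentum is not conserved, and it might drift away during infinitely many passages. In \cite{GMSS} it is controlled by a scattering map, which requires transversality for every orientation of the parabola. Our lower bound holds only on a small disc of orientations and angular momenta. We replace the scattering map by a weak KAM solution for the whole family of passage maps, and we adjust the energy only inside that disc. Here we borrow ideas from Mather \cite{Mat}, Fathi \cite{Fat} and Bernard \cite{Ber}.

\section{Main results}

For a path $\om:\R\to\C^N$ put
$$I_\om(t)=\sum m_i|\om_i(t)|^2,\qquad Q_\om(t)=\sum m_i\om_i(t)^2 .$$
These two functions encode the inertia tensor.

\begin{dfn}
A \textbf{limit motion} of $q$ is a locally uniform limit of shifts $q(\cdot+t_n)$ with $t_n\to+\infty$. A function $f$ has a \textbf{uniform mean} if $\ell^{-1}\int_s^{s+\ell}f\,dt$ converges to a constant as $\ell\to\infty$, uniformly in $s\in\R$.
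\end{dfn}

\begin{asm}\label{asm}
$q|_\R$ is a bounded collision-free solution of \eqref{eq;N}, and it has at least one limit motion $\om$ for which $I_\om$ and $Q_\om$ have uniform means.
\end{asm}

\begin{thm}\label{thm;main}
Under Assumption \ref{asm} there is a constant $C$ such that, for every sufficiently large $R$, equation \eqref{eq;R} has uncountably many solutions $x:\R\to\R^2$ with the following properties:
\begin{enumerate}
\item[(a)] $|x(t)|\ge R$ for all $t$, so that $x$ is collision-free;
\item[(b)] $x$ is hyperbolic as $t\to-\infty$;
\item[(c)] $x$ is oscillatory as $t\to+\infty$, and more precisely
$$\liminf_{t\to+\infty}|x(t)|\le CR,\qquad \limsup_{t\to+\infty}t^{-2/3}|x(t)|>0 .$$
\end{enumerate}
A similar result holds with the direction of time reversed.
\end{thm}

These solutions are comets that arrive from infinity with positive speed and are captured permanently. The main case of the theorem is the following.

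\begin{thm}\label{thm;periodic}
Let $N\ge2$ and let the masses be arbitrary. The conclusions of Theorem \ref{thm;main} hold for every collision-free solution $q$ of \eqref{eq;N} that is periodic, periodic up to a rotation, quasi-periodic or almost periodic. They also hold for every bounded collision-free solution that has one of these as a limit motion.
\end{thm}

\begin{rem}
The uniform means are used only in Lemma \ref{lem;lead}. We do not know whether the theorem holds for all bounded collision-free $q$, or for non-planar primaries. We obtain neither oscillation in both time directions nor hyperbolic invariant sets, so for two primaries \cite{GMS,Ell} contain finer information.
\end{rem}

\section{Passages far from the primaries}

The centre of mass of a bounded solution is at rest, and we put it at the origin. After rescaling, $\sum m_i=1$ and $|q_i|\le1$.

\begin{lem}\label{lem;hull}
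There is a constant $C_q$ with $|q(t)-q(t')|\le C_q|t-t'|^{1/2}$ for all $t,t'$. No limit motion of $q$ is constant.
\end{lem}

\begin{proof}
Let $K$ be the kinetic energy and $\mathcal U$ the force function of the primaries. Then $K-\mathcal U$ is constant and $\ddot I_q=2K+2(K-\mathcal U)$. Integrating against translates of a bump function shows that $\int_t^{t+1}K$ and $\int_t^{t+1}\mathcal U$ are bounded. This gives the H\"older estimate.

Suppose shifts of $q$ converge to a constant configuration. By the bound on $\int\mathcal U$ it is not a total collision. Consider the bodies located at an extreme point of its convex hull. Their centre of mass converges to a constant, while its acceleration converges locally uniformly to a non-zero vector. This is impossible.
\end{proof}

Let $\cQ$ be the set of paths $\om$ with $|\om_i|\le1$ and $\sum m_i\om_i=0$ that satisfy this H\"older estimate. It is a compact metric space under locally uniform convergence. Choose a minimal set $\Omega$ of the shift flow in the orbit closure of the limit motion from Assumption \ref{asm}. Every element of $\Omega$ is a limit motion of $q$, and the means of $I_\om,Q_\om$ exist uniformly on $\Omega$. The mean $\bar I$ of $I_\om$ is positive. Otherwise minimality would give $\Omega=\{0\}$, contrary to Lemma \ref{lem;hull}.

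We introduce a large parameter $g$ and, from now on, \emph{measure lengths in units of $g^2$ and times in units of $g^3$}. A path $\om\in\cQ$ then places the primaries at $g^{-2}\om_i(g^3t)$. We write $\om^s$ for the shift of $\om$ by the new time $s$. The letters $c,C$ denote positive constants independent of $g$ and $\om$, and
$$h=\tfrac{\pi}{2}\bar I\,g^{-4}.$$

Put $x=\zeta^2$ and $\bar x=\xi^2$. The force function acting on the massless body is $(\zeta\xi)^{-1}+W$, where
\begin{equation}\label{eq;W}
W=\frac1{\zeta\xi}\Big(\sum_i m_i\Big(1-\frac{\om_i(g^3t)}{g^2\zeta^2}\Big)^{-1/2}\Big(1-\frac{\bar\om_i(g^3t)}{g^2\xi^2}\Big)^{-1/2}-1\Big).
\end{equation}
We allow $\zeta$ and $\xi$ to be independent complex variables; \emph{the time $t$ is always real}. Since the centre of mass is at the origin, for $|g\zeta|,|g\xi|\ge2$ we have
\begin{equation}\label{eq;Wb}
|W|+|\zeta W_\zeta|+|\xi W_\xi|\le C|\zeta\xi|^{-1}\big(|g\zeta|^{-2}+|g\xi|^{-2}\big)^2 .
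\end{equation}

Let $(\tht,G,T,E)$ be the osculating elements: argument of pericentre, angular momentum, time of pericentre and Kepler energy. The corresponding Kepler motion is given by
$$\zeta''=\tfrac12E\zeta,\qquad \zeta(0)=\ex^{i\tht/2}G/p,\qquad \zeta'(0)=i\ex^{i\tht/2}p/2,\qquad p=\big(1+\sqrt{1+2EG^2}\big)^{1/2}.$$
Here $'=d/d\tau$, $t=T+\int_0^\tau\zeta\xi\,d\tau$, and $\xi$ is obtained by replacing $i$ with $-i$. For $E<0$ the element $T$ is defined modulo the period $P(E)=2\pi(-2E)^{-3/2}$. We set $P(0)=\infty$. Let $\cR(\tht,G,T,E,t)$ be $W$ evaluated on this motion. The equations of motion become
\begin{equation}\label{eq;el}
\dot\tht=-\cR_G,\qquad \dot G=\cR_\tht,\qquad \dot T=\cR_E,\qquad \dot E=-\cR_T .
\end{equation}

Below $c_0$ is a small and $C_0$ a large absolute constant, and $\cN$ is the complex $c_0$-neighbourhood of $\R\times[\frac12,2]$.

\begin{dfn}
Given $s\in\R$, put $\rho(t)=(1+|t-s|)^{2/3}$. A pair $(b,e)$ is an \textbf{admissible end} for $s$ in either of two cases:
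\begin{enumerate}
\item $b=\pm\infty$ and $e=0$;
\item $C_0\le|b-s|<\infty$, and $|e-e^*|<c_0/\rho(b)$ for some real $e^*\le0$ with $|b-s|\le\frac23P(e^*)$.
\end{enumerate}
\end{dfn}

\begin{lem}\label{lem;bvp}
Let $g$ be large, $\om\in\cQ$ and $(\tht_0,G_0)\in\cN$.
\begin{enumerate}
\item[(a)] Let $(b,e)$ be an admissible end for $s$ and let $|T_0-s|<c_0$. Prescribe $E(b)=e$, and prescribe the values $\tht_0,G_0,T_0$ of the other elements, each at $s$ or at $b$. Between $s$ and $b$ there is exactly one such solution of \eqref{eq;el} for which $|\tht-\tht_0|$, $|G-G_0|$, $|T-T_0|$ and $\rho|E-e|$ are less than $c_0$. It satisfies $c\rho\le|\zeta|^2,|\xi|^2\le C\rho$ and
\begin{equation}\label{eq;dev}
|\tht-\tht_0|+|G-G_0|+|T-T_0|+\rho^3|E-e|\le Cg^{-4}.
\end{equation}
\item[(b)] Let $(a,e_-)$ and $(b,e_+)$ be admissible ends with $a<s<b$. The same conclusions hold for the problem
$$\tht(a)=\tht_0,\quad G(b)=G_0,\quad T(s)=s,\quad E(a)=e_-,\quad E(b)=e_+,$$
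in which $\tht,G,T$ are continuous and $E$ may have a jump $j=E(s^+)-E(s^-)$. We call this broken solution a \textbf{passage}.
\item[(c)] These solutions are holomorphic in the complex data and real for real data. They are Lipschitz functions of $\om$ in the supremum norm, with constant $C$. They converge locally uniformly when $\om$, the data and the ends converge, also when an end tends to infinity.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $t$ between $s$ and $b$, and let $G\in[\frac12,2]$. The Kepler scaling which divides lengths by $\rho(t)$ replaces $(t-s,G,e^*)$ by $(\rho^{-3/2}(t-s),\rho^{-1/2}G,\rho e^*)$. These triples lie in a compact set on which $\zeta$ and $\xi$ are analytic and non-zero. Indeed, the limit points with $G=0$ describe rectilinear orbits at times strictly between two collisions.

Hence, if $c_0$ is small, $\zeta$ and $\xi$ are holomorphic and of size $\rho^{1/2}$ on the set where $(\tht,G)$ is within $4c_0$ of $\R\times[\frac12,2]$, $|T-s|<4c_0\rho^{3/2}$ and $|E-e^*|<4c_0/\rho$. By \eqref{eq;Wb} and Cauchy's estimates, on a slightly smaller set
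\begin{equation}\label{eq;Rb}
|\cR|+|\cR_\tht|+|\cR_G|\le Cg^{-4}\rho^{-3},\qquad |\cR_E|\le Cg^{-4}\rho^{-2},\qquad|\cR_T|\le Cg^{-4}\rho^{-9/2}.
\end{equation}
All these bounds are integrable in $t$, and $|\int_t^b\rho^{-9/2}|\le C\rho(t)^{-3}$.

Write \eqref{eq;el} in integral form, starting each integral where that element is prescribed. Use the supremum norm with weight $\rho$ for $E$. The resulting operator is holomorphic on the ball of radius $\frac32c_0$, and its values satisfy \eqref{eq;dev}. By Cauchy's estimates it is a contraction on the ball of radius $c_0$. This proves (a), (b) and the holomorphic dependence.

A change of $\om$ by $\delta$ changes $\cR$ by $O(\delta g^{-4}\rho^{-3})$, which gives the Lipschitz dependence. The last claim follows from Ascoli's theorem, dominated convergence and uniqueness.
\end{proof}

To a passage we attach the number
$$\cS=\int_a^b\Big((G-G_0)\dot\tht-(E-e_\pm)\dot T+\cR\Big)dt,$$
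with $e_-$ for $t<s$ and $e_+$ for $t>s$. It is $2\pi$-periodic in $\tht_0$.

\begin{lem}\label{lem;gen}
For fixed $a,b$, the function $\cS$ is $C^1$ in $(\tht_0,G_0,e_-,e_+,s)$, and
\begin{equation}\label{eq;dS}
\begin{aligned}
d\cS={}&(G_0-G(a))\,d\tht_0+(\tht_0-\tht(b))\,dG_0+(s-T(a))\,de_-+(T(b)-s)\,de_+\\
&+\big(e_--e_++(1+O(g^{-4}))\,j\big)\,ds .
\end{aligned}
\end{equation}
At an infinite end the term $de_\pm$ is absent.
\end{lem}

\begin{proof}
The integral $\int(G\dot\tht-E\dot T+\cR)\,dt$ is the Hamiltonian action of \eqref{eq;el}. If the time of the jump is kept fixed, its variation is $[G\,\delta\tht-E\,\delta T]_a^b+j\,\delta T(s)$. Moving the time of the jump, with the value of $T$ there fixed, contributes $\cR(s^-)-\cR(s^+)$. By \eqref{eq;Rb} this is $O(g^{-4})j$. Finally, $\cS$ is this action plus
$$-G_0(\tht(b)-\tht_0)+e_+(T(b)-s)+e_-(s-T(a)).$$
Adding the variations gives \eqref{eq;dS}. At infinite ends all integrals converge by \eqref{eq;Rb}.
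\end{proof}

For $a=-\infty$ and $b=+\infty$ we write $\cS=hS_{\om^s}(\tht_0,G_0)$. The functions $S_\om$ are holomorphic and uniformly bounded on $\cN$, and they depend continuously on $\om\in\cQ$. By Lemma \ref{lem;bvp}(c), for fixed $g$,
\begin{equation}\label{eq;conv}
\cS-hS_{\om^s}\to0\quad\text{as } s-a,\ b-s\to\infty,
\end{equation}
uniformly in $\om$, in the admissible $e_\pm$, and on smaller neighbourhoods of $\R\times[\frac12,2]$.

We shall often use the two-constants theorem \cite{Ran}. It says that a holomorphic function bounded by $1$ on a plane domain, and by $\delta$ on a closed set, is bounded at each point by $\delta^\varkappa$, where $\varkappa$ is the harmonic measure of that set at the point. In several variables we apply it to one variable at a time.

\begin{lem}\label{lem;lead}
As $g\to\infty$, $S_\om(\tht,G)\to G^{-3}$ uniformly for $\om\in\Omega$ and for $(\tht,G)$ in a fixed complex neighbourhood of $\R\times[\frac12,2]$.
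\end{lem}

\begin{proof}
By \eqref{eq;dev} and \eqref{eq;Rb}, $hS_\om$ equals the integral of $W$ along the unperturbed parabola, up to $O(g^{-8})$. For real data, write $x=r\ex^{i(\tht+f)}$. Then
$$W=g^{-4}r^{-3}\Big(\tfrac14I_\om(g^3t)+\tfrac34\re\big(Q_\om(g^3t)\ex^{-2i(\tht+f)}\big)\Big)+O(g^{-6}r^{-4}).$$
In the limit $g\to\infty$, the functions $I_\om$ and $Q_\om$ may be replaced by their means. Now $r^{-3}dt=G^{-3}(1+\cos f)\,df$ for $|f|<\pi$. The integral of $1+\cos f$ is $2\pi$ and that of $(1+\cos f)\ex^{-2if}$ is zero. This proves the claim for real data, and the two-constants theorem extends it to complex data.
\end{proof}

\section{A lower bound for the splitting}

The dependence of a passage on its time is measured by
$$\eta=\max\big\{|S_\om(\tht,G)-S_{\om'}(\tht,G)|:\ \om,\om'\in\Omega,\ \tht\in\R,\ |G-1|\le\tfrac1{10}\big\}.$$
By Lemma \ref{lem;lead}, $\eta\to0$ as $g\to\infty$.

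\begin{prop}\label{prop;split}
After a reflection of the plane if necessary, $\eta\ge\exp(-g^{7/2})$ for all large $g$.
\end{prop}

\begin{proof}
\emph{Step 1: the choice of $\om$.} Put $M_k=\sum m_i\om_i^k$, so that $M_1=0$. We claim that, possibly after a reflection, there are $\om\in\Omega$ and $k\ge2$ with
\begin{equation}\label{eq;mom}
\int_\R M_k(t)\,(t-i)^{-k-3/2}\,dt\ne0 .
\end{equation}
A reflection replaces $M_k$ by $\bar M_k$. So if the claim fails, the integral vanishes for all shifts of $M_k$ and of $\bar M_k$. The Fourier transform of the kernel has no zeros on one open half-line. By Wiener's theorem \cite{Kat}, the Fourier transforms of $M_k$ and $\bar M_k$ both vanish on that half-line. Hence that of $M_k$ is supported at $0$, and the bounded function $M_k$ is constant. As this holds for all $k$, the measure $\sum m_i\delta_{\om_i(t)}$ is constant. By continuity so is $\om$, contrary to Lemma \ref{lem;hull}. We fix $\om$ satisfying \eqref{eq;mom}.

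\emph{Step 2: coordinates near a complex singularity.} With $'=\zeta\xi\,d/dt$ and $\Phi=E+\xi W_\xi$, the equations of motion give
$$2\zeta'\xi'=1+E\zeta\xi,\qquad \zeta''=\tfrac12\zeta\Phi,\qquad E'=W_\zeta\zeta'+W_\xi\xi'.$$
Put
$$A=\zeta',\quad X=\zeta/A,\quad Y=A\xi,\quad J=\tfrac12X-Y,\quad Z=t-\tfrac16X^3+\tfrac12JX^2 .$$
A direct computation yields
\begin{equation}\label{eq;AJZ}
\begin{gathered}
\frac{\dot A}A=\frac{\Phi}{2Y},\qquad \dot J=-\Big(\frac X{4Y}+\frac12\Big)\Phi-\frac E2,\qquad \dot Z=\frac{X^2}2(\Phi+\dot J),\\
\dot E=\frac{\zeta W_\zeta}{X^2Y}+\frac{(1+EXY)\,\xi W_\xi}{2XY^2}.
\end{gathered}
\end{equation}
On the Kepler parabola with elements $(\tht,G,T,0)$ we have
\begin{equation}\label{eq;par}
A=i\ex^{i\tht/2}/\sqrt2,\qquad J=-iG,\qquad Z=T+iG^3/3 .
\end{equation}
Thus $Z$ is the complex time at which $\zeta$ vanishes. We recover $X$ and $Y$ from
$$X=iJ(\sigma-i),\qquad Y=\tfrac12iJ(\sigma+i),\qquad \tfrac12\big(\sigma+\tfrac13\sigma^3\big)=\frac{t-Z}{(iJ)^3}+\frac i3 .$$
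Here $\sigma$ is the branch that is real on the real axis and holomorphic in the plane slit along $\pm i[\frac13,\infty)$.

Let $\mu>0$ be a small constant. Consider data $(A_0,J_0,Z_0)$ at $t=0$ with
\begin{equation}\label{eq;dom}
|J_0+i|<\mu,\qquad |\re Z_0|<10\im Z_0<5,\qquad \frac1{\mu g^2\im Z_0}<|A_0|^2<\mu g^2 .
\end{equation}
Put $\lambda=|t-Z_0|$, which is comparable to $|t|+\im Z_0$, and $\phi=\min(\lambda^{-1/2},\lambda^{-2})$. On either half-line $\pm t\ge0$ consider the ball of functions
\begin{equation}\label{eq;ball}
|\log(A/A_0)|<\mu,\quad |J-J_0|<\mu,\quad |Z-Z_0|<\mu\min(\lambda,1),\quad |E|<\mu^{3/2}\phi .
\end{equation}
In this ball the argument of $\sigma$ stays at distance at least $c\lambda$ from the upper slit, and at least $c(1+\lambda)$ from the lower one. So $|X|\asymp\lambda^{1/2}$ and $|Y|\asymp1$ for $\lambda\le1$, while $|X|\asymp|Y|\asymp\lambda^{1/3}$ for $\lambda\ge1$. By \eqref{eq;dom},
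$$|g\zeta|^{-2}+|g\xi|^{-2}\le C\mu\min(1,\lambda^{-2/3}).$$
Then \eqref{eq;Wb} gives $|\zeta W_\zeta|+|\xi W_\xi|\le C\mu^2\phi$, and the right-hand sides of \eqref{eq;AJZ} satisfy
\begin{equation}\label{eq;rates}
\begin{gathered}
|\dot A/A|+|\dot J|\le C\mu^{3/2}\phi,\qquad |\dot Z|\le C\mu^{3/2}\min(\lambda^{1/2},\lambda^{-4/3}),\\
|\dot E|\le C\mu^2\min(\lambda^{-3/2},\lambda^{-3}).
\end{gathered}
\end{equation}
Integrate the first three equations from $0$, and the last from $\pm\infty$ with $E(\pm\infty)=0$. This holomorphic operator maps the ball into the concentric ball scaled by $C\mu^{1/2}$. For small $\mu$ it therefore has a unique fixed point, which depends holomorphically on the data.

Let $\cE^\pm(A_0,J_0,Z_0)$ be the value of $E(0)$ at this fixed point, and put $\cD=\cE^+-\cE^-$. These functions are even in $A_0$ and bounded by $C(\im Z_0)^{-1/2}$.

\emph{Step 3: a complex point at which $\cD$ is large.} Take
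\begin{equation}\label{eq;target}
A_0^2=izg/2,\qquad J_0=-i,\qquad Z_0=ig^{-3},
\end{equation}
with a constant $z\in\C$, $|z|>4/\mu$. Put $t=g^{-3}\hat t$ and let $g\to\infty$ with $\hat t$ fixed. By \eqref{eq;rates}, $A/A_0\to1$, $J\to-i$ and $Z-Z_0=o(\lambda)$. Hence
$$g^3X^2\to-2i(\hat t-i),\qquad Y\to i/2,\qquad g^2\zeta^2\to z(\hat t-i),\qquad |g\xi|\to\infty .$$
We have $\cD=-\int_\R\dot E\,dt$, where the integral is taken along the two fixed points. By \eqref{eq;rates}, $g^{-9/2}|\dot E|\le C|\hat t-i|^{-3/2}$. The second term of $\dot E$ in \eqref{eq;AJZ} is $O(\lambda^{-1})$ and does not contribute to the limit. We expand \eqref{eq;W} in the first term and use dominated convergence. This gives
$$\lim_{g\to\infty}g^{-3/2}\cD=c_*\sum_{k\ge2}(2k+1)\binom{2k}{k}(4z)^{-k}\int_\R M_k(\hat t)\,(\hat t-i)^{-k-3/2}\,d\hat t ,$$
with an absolute constant $c_*\ne0$. By \eqref{eq;mom} this power series in $1/z$ is not identically zero. We fix $z$ so that the limit is non-zero.

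\emph{Step 4: the real domain.} Suppose $\eta<\exp(-g^{7/2})$ along a sequence $g\to\infty$. Call a quantity \emph{negligible} if it is $O(\exp(-cg^{7/2}))$ for some $c>0$.

Consider the passages with infinite ends, real $\tht_0$ and $|G_0-1|\le\frac1{10}$. By \eqref{eq;dS},
$$h\,\partial_sS_{\om^s}=(1+O(g^{-4}))\,j(s).$$
By Lemmas \ref{lem;hull} and \ref{lem;bvp}(c), $|j(s)-j(s')|\le Cg^{3/2}|s-s'|^{1/2}$. So $j$ keeps its sign and half its size on an interval of length $cg^{-3}j(s)^2$. Integration gives $|j(s)|^3\le Cg^3\eta$. Hence all these jumps are negligible.

For $(\tht,G,T)$ near $\R\times\{1\}\times\{0\}$, let $x^-$ be the solution of Lemma \ref{lem;bvp}(a) with these elements at time $0$ and with $E(-\infty)=0$. Suppose first that the data are real. Follow $x^-$ to the nearby time $s$ at which $T(s)=s$. Let $x^+$ be the solution with the same $\tht,G,T$ at time $s$ and with $E(+\infty)=0$. Together they form a passage. So their states are negligibly close at time $s$, and hence at time $0$.

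On its half-line each $x^\pm$ satisfies $|E|\le Cg^{-4}(1+|t|)^{-2}$. By \eqref{eq;rates} it cannot leave the ball \eqref{eq;ball} centred at its own data. Therefore it is the fixed point of Step 2, and its energy at time $0$ is given by $\cE^\pm$. Since $\cE^+$ is uniformly Lipschitz near these data, $\cD$ is negligible at the data $(A_0,J_0,Z_0)$ of $x^-$.

These data are holomorphic functions of $(\tht,G,T)$ on a fixed complex neighbourhood, and they differ from \eqref{eq;par} by $O(g^{-4})$. By the two-constants theorem and Rouch\'e's theorem, $\cD$ is negligible on the set
$$|A_0|^2=\tfrac12,\qquad J_0=-i,\qquad |Z_0-i/3|\le c .$$

\emph{Step 5: propagation of smallness.} For these $J_0,Z_0$, apply the three-circles theorem in the variable $A_0^2$, between the radii $\frac12$ and $\frac12\mu g^2$. At the radius $|z|g/2$ the exponent tends to $\frac12$. So $\cD$ is still negligible at $A_0^2=izg/2$.

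Now fix this $A_0$ and let $Z_0$ vary in the truncated sector
$$|\re Z_0|<10\big(\im Z_0-\tfrac12g^{-3}\big),\qquad \im Z_0<\tfrac12 .$$
There \eqref{eq;dom} holds and $g^{-3/2}|\cD|\le C$. The opening angle is $\vartheta=2\arctan10$, and $3\pi/\vartheta<13/4$. Hence the disc $|Z_0-i/3|\le c$ has harmonic measure at least $cg^{-13/4}$ at the point $ig^{-3}$. At the point \eqref{eq;target} we obtain
$$g^{-3/2}|\cD|\le C\exp(-cg^{1/4})\to0 .$$
This contradicts Step 3.
\end{proof}

Theorem \ref{thm;main} is invariant under reflections, so we assume the conclusion of Proposition \ref{prop;split} from now on.

\begin{lem}\label{lem;disc}
For large $g$ there are $\om^+,\om^-\in\Omega$ and a real point $y_B=(\tht_B,G_B)$ with $|G_B-1|\le\frac15$, such that
$$S_{\om^+}>S_{\om^-}\quad\text{on the disc }B=\{|y-y_B|<\beta\},\qquad \beta=c/\log(1/\eta).$$
\end{lem}

\begin{proof}
Choose $f=S_\om-S_{\om'}$ and a point $(\tht_1,G_1)$ at which the maximum $\eta$ is attained. By Lemma \ref{lem;lead}, $|f|\le1$ on a fixed complex neighbourhood of $\R\times[\frac12,2]$. Put
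$$\Lambda=200\log(1/\eta),\qquad \tilde f=f\exp(-\Lambda(G-G_1)^2).$$
The maximum $M\ge\eta$ of $|\tilde f|$ on $\R\times[\frac12,2]$ is attained at a point $y_B$ with $|G_B-G_1|\le\frac1{10}$.

For a real unit vector $\mathbf n$, consider the function $z\mapsto\tilde f(y_B+z\mathbf n)$ on a disc of fixed radius. It is bounded by $M\ex^{2\Lambda}$ on the disc and by $M$ on its real diameter. The two-constants theorem in the two half-discs bounds it by $CM$ for $|z|\le1/\Lambda$. By Cauchy's estimate it has no zeros for $|z|<c/\Lambda$. So $f$ has a fixed sign on $B$.
\end{proof}

By the two-constants theorem there is $\gamma>0$ such that $\|S_\om-S_{\om'}\|_{C^2(\R\times[1/2,2])}\le\eta^\gamma$ for all $\om,\om'\in\Omega$ and large $g$. Put $\ep=\eta^\gamma+h^4$. Since $\eta\to0$, $h=O(g^{-4})$ and $\beta\ge cg^{-7/2}$, we have
\begin{equation}\label{eq;scales}
h+\ep^{1/3}=o(\beta)\qquad\text{as }g\to\infty .
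\end{equation}

\section{A weak KAM solution for the passage maps}

In this section all variables are real. Let $\Sigma$ be a smooth function on $\R$ which equals $G^{-3}$ on $[\frac12,2]$ and satisfies $c\le\Sigma''\le C$. Let $\chi(G)$ be a cut-off function supported in $(\frac12,2)$ and equal to $1$ on $[0.6,1.5]$. We replace $S_\om$ by $\Sigma+\chi\cdot(S_\om-\Sigma)$ and keep the notation. By Lemma \ref{lem;lead}, $c\le\partial_G^2S_\om\le C$ on $\R^2$ for $\om\in\Omega$ and large $g$.

Define the map $F_\om:(\tht,G)\mapsto(\tht',G')$ by
\begin{equation}\label{eq;F}
\tht'=\tht-h\,\partial_GS_\om(\tht,G'),\qquad G=G'-h\,\partial_\tht S_\om(\tht,G').
\end{equation}
In the region $\chi=1$, by \eqref{eq;dS}, it sends the incoming elements of a passage to the outgoing ones. It is generated by
$$L_\om(\tht,\tht')=\min_{G'}\big(G'(\tht'-\tht)+hS_\om(\tht,G')\big),$$
in the sense that $G=-\partial_\tht L_\om$ and $G'=\partial_{\tht'}L_\om$. The function $L_\om$ is concave in $\tht'$, which is why we shall maximize. Write $F=F_{\om^-}$. Then
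\begin{equation}\label{eq;close}
|F_\om-F|\le Ch\ep,\qquad|L_\om-L_{\om^-}|\le Ch\ep,\qquad \|DF\|\le1+Ch .
\end{equation}

The map $F$ has an approximate first integral, by the usual interpolation of a map close to the identity (see \cite{BG}). Indeed, the time-$h$ map of a Hamiltonian $-H$ has the form \eqref{eq;F}, with $S_\om$ replaced by $H+hP_1(H)+h^2P_2(H)+\cdots$, where the $P_k$ are differential polynomials. Solving order by order, we find $H=S_{\om^-}+O(h)$, periodic in $\tht$, with
\begin{equation}\label{eq;H}
|H\circ F-H|\le Ch^5\le Ch\ep\quad\text{on }\R\times[0.7,1.3].
\end{equation}
The level curve of $H$ through $y_B$ is a periodic graph $G=\Gamma(\tht)$, and $\Gamma-G_B\to0$ in $C^1$ as $g\to\infty$. Let $v$ be a primitive of $\Gamma$.

There are a continuous function $w$, with $w+v$ $2\pi$-periodic, and a number $\alpha$ such that
\begin{equation}\label{eq;wkam}
w(\tht)=\max_{\tht'\in\R,\ \om\in\Omega}\big(L_\om(\tht,\tht')+w(\tht')\big)-\alpha .
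\end{equation}
This follows from Schauder's theorem as in \cite{Fat}: modulo constants, the maximum on the right defines a continuous operator with equi-Lipschitz values. The function $w$ is semiconvex, being a maximum of functions with uniformly bounded second derivatives. Put
$$V=\{(\tht,-w'(\tht)):\ w\text{ is differentiable at }\tht\}.$$

A sequence $(\tht_k,\om_k)$ is \textbf{calibrated} if each $(\tht_k,\om_k)$, $k\ge1$, attains the maximum in \eqref{eq;wkam} for $\tht=\tht_{k-1}$. A semiconvex function is differentiable wherever a $C^1$ function touches it from above. So a calibrated sequence starting at a point $y_0\in V$ defines points $y_k=(\tht_k,G_k)\in V$ with $y_k=F_{\om_k}(y_{k-1})$.

\begin{prop}\label{prop;V}
For large $g$, every $(\tht,G)\in V$ satisfies $|G-\Gamma(\tht)|\le C\ep^{1/3}$.
\end{prop}

\begin{proof}
Let $\varphi(\tht)$ be the first component of $F(\tht,\Gamma(\tht))$. By \eqref{eq;H} the second component is $\Gamma(\varphi(\tht))+O(h\ep)$. Put
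$$D_\om(\tht,\tht')=L_\om(\tht,\tht')+v(\tht)-v(\tht').$$
Along $\tht'=\varphi(\tht)$ both first derivatives of $D_{\om^-}$ are $O(h\ep)$. Moreover $-C/h\le\partial_{\tht'}^2D_{\om^-}\le-c/h$. With \eqref{eq;close} this gives a constant $\alpha_0$ such that
\begin{equation}\label{eq;D}
-Ch\ep-\frac Ch(\tht'-\varphi(\tht))^2\le D_\om(\tht,\tht')-\alpha_0\le Ch\ep-\frac ch(\tht'-\varphi(\tht))^2 .
\end{equation}
The periodic function $\tilde w=w+v$ satisfies \eqref{eq;wkam} with $D_\om$ in place of $L_\om$. Evaluating at its maximum and minimum points gives $|\alpha-\alpha_0|\le Ch\ep$.

Next, $0\le\varphi(\tht)-\tht\le Ch$. So any point can be joined to any other, modulo $2\pi$, by $\lceil1/h\rceil$ steps $\tht\mapsto\varphi(\tht)+\kappa h$, with a suitable constant $\kappa\in[0,C]$. The lower bound in \eqref{eq;D} then shows that the oscillation of $\tilde w$ is at most $C$.

Take an infinite calibrated sequence starting at $y_0\in V$, and put $d_k=|G_k-\Gamma(\tht_k)|$. By \eqref{eq;F} and \eqref{eq;close}, $|\tht_{k+1}-\varphi(\tht_k)|\ge chd_k-Ch\ep$. Summing the upper bound in \eqref{eq;D} over any $n$ consecutive steps, we get
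\begin{equation}\label{eq;sum}
h\sum d_k^2\le Cnh\ep+C .
\end{equation}
In particular $\liminf d_k\le C\ep^{1/2}$.

Let $\delta=K\ep^{1/3}$ with a large constant $K$. Near the graph of $\Gamma$ the steps have length $O(h)$, the number $|H(y_k)-H(y_B)|$ is comparable to $d_k$, and $H$ changes by at most $Ch\ep$ in each step. So if $d_0>C\delta$, the sequence must later cross the region $\delta/2\le|H-H(y_B)|\le\delta$, and it spends $n\ge c\delta/(h\ep)$ consecutive steps there. Then \eqref{eq;sum} gives $c\,nh\delta^2\le Cnh\ep+C$. Since $\delta^2\gg\ep$, this implies $\delta^3\le C\ep$, which is false for large $K$.
\end{proof}

\section{Proof of Theorem \ref{thm;main}}

We now fix a large $g$ and return to the actual primaries $q$. Angles are compared modulo $2\pi$.

\begin{dfn}
A real solution of \eqref{eq;R} is \textbf{good} if on some half-line $[s,\infty)$ it is the solution of Lemma \ref{lem;bvp}(a) with all data prescribed at $b=+\infty$, and if its limit $y_0=(\tht,G)(+\infty)$ satisfies $y_0\in V$ and $|y_0-y_B|<\beta/2$.
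\end{dfn}

\begin{prop}\label{prop;step}
\begin{enumerate}
\item[(a)] Every good solution is the limit, at time $s$, of good solutions $x_\nu$ with the following properties: $|x_\nu|\ge c$ on $[s,\infty)$, and there are times $a^\nu<t^\nu$ with $a^\nu\to\infty$, $|x_\nu(a^\nu)|\ge c(a^\nu)^{2/3}$ and $|x_\nu(t^\nu)|\le C$.
\item[(b)] There are a good solution and a time $t_*$ such that $|x|\ge c$ on $[t_*,\infty)$, and such that all solutions close to it at time $t_*$ are hyperbolic as $t\to-\infty$, with $|x|\ge c$ on $(-\infty,t_*]$.
\end{enumerate}
\end{prop}

\begin{proof}
(a). Let $y_0=(\tht^0,G^0)$ and $T_0$ be the limits of the elements of the given solution, with $\tht^0$ chosen near $\tht_B$.

\emph{Step 1: the limit problem.} Since $w'(\tht^0)=-G^0$, there is a $C^1$ function $u$ on a compact interval $\mathcal I$ around $\tht^0$ such that $u+w$ has its only maximum at $\tht^0$; see \cite[\S10.1]{Eva}. Then $u'(\tht^0)=G^0$.

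Let $n$ be the first integer for which the angle of $F^n(y_0)$ exceeds $\tht_B+2\pi$. We have $c/h\le n\le C/h$. By \eqref{eq;close}, every calibrated sequence starting at $y_0$ satisfies $|y_k-F^k(y_0)|\le C\ep$ for $k\le n$. By Proposition \ref{prop;V} and \eqref{eq;scales},
\begin{equation}\label{eq;ret}
|y_{n-1}-y_B|<\beta/4,\qquad |y_n-y_B|<\beta/4 .
\end{equation}

Let $\Theta$ be the compact set of $\boldsymbol\tht=(\tht_0,\dots,\tht_n)$ with $\tht_0\in\mathcal I$ and
$$3\cdot1.4^{-4}\le(\tht_k-\tht_{k-1})/h\le3\cdot0.65^{-4}.$$
On $\Theta$ the minima defining the $L_\om$ are attained in $(0.6,1.5)$, where the cut-off has no effect. Consider on $\Theta\times\Omega^n$ the function
$$\A(\boldsymbol\tht;\om_1,\dots,\om_n)=u(\tht_0)+\sum_{k=1}^nL_{\om_k}(\tht_{k-1},\tht_k)+w(\tht_n).$$
By \eqref{eq;wkam} its maximizers are exactly the calibrated sequences starting at $y_0$. They lie in the interior of $\Theta$.

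We claim that \emph{no maximizer has $\om_1=\om^-$ or $\om_n=\om^-$.} Let $k=1$ or $n$, and let $G^+$ realize the minimum in $L_{\om^+}(\tht_{k-1},\tht_k)$. The point $(\tht_{k-1},G^+)$ is within $C(h+\ep)$ of $y_{k-1}$, so it lies in $B$. By Lemma \ref{lem;disc},
$$L_{\om^-}(\tht_{k-1},\tht_k)\le G^+(\tht_k-\tht_{k-1})+hS_{\om^-}(\tht_{k-1},G^+)<L_{\om^+}(\tht_{k-1},\tht_k).$$
This proves the claim.

\emph{Step 2: the time windows.} For each $\nu\in\mathbb N$ we choose three numbers $\ell,D,\tau$ in turn. Distances are measured in $\cQ$.
\begin{itemize}
\item By minimality, choose $\ell\ge\nu$ so that every orbit segment of length $\ell$ is $1/\nu$-dense in $\Omega$, and so that $(\om^-)^\ell$ is within $1/\nu$ of $\om^-$.
\item By recurrence, choose $D\ge\nu\ell^3$ so that $(\om^-)^D$ and $(\om^-)^{D+\ell}$ are within $2/\nu$ of $\om^-$.
\item As $\om^-$ is a limit motion, choose $\tau\ge2D+2|T_0|$ so that $q^{\tau+t}$ is within $1/\nu$ of $(\om^-)^t$ for $0\le t\le D+\ell$.
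\end{itemize}
From now on $o(1)$ refers to $\nu\to\infty$. Put $\Delta_0=\tau-T_0$, and $\Delta_k=\Delta=D/(n-1)$ for $1\le k<n$. The time $t_k$ of the $k$-th passage will vary in the window
$$\mathcal I_k=\begin{cases}\tau+(k-1)\Delta+[0,\ell],& k=1\text{ or }n,\\ \tau+(k-1)\Delta+[-\Delta/100,\Delta/100],&1<k<n.\end{cases}$$
For $t_k\in\mathcal I_k$ the shift $q^{t_k}$ is within $o(1)$ of $\Omega$. At the end points of $\mathcal I_1$ and $\mathcal I_n$ it is within $o(1)$ of $\om^-$. Finally put $t_0=T_0$ and
$$a_0=\tau-\Delta_0/2,\qquad a_k=\tau+(k-\tfrac12)\Delta\quad(1\le k<n),\qquad a_n=+\infty .$$

\emph{Step 3: the finite problem.} Let $G_k\in[0.6,1.5]$ for $1\le k\le n$. For $0\le k<n$ let $e_k<0$ satisfy $0.9\Delta_k\le P(e_k)\le1.1\Delta_k$, and put $e_n=0$. For large $\nu$ the ends $(a_{k-1},e_{k-1})$ and $(a_k,e_k)$ are admissible for $t_k$. Let $\cS_k$ be the value of $\cS$ for the passage on $[a_{k-1},a_k]$ with data $(\tht_{k-1},G_k,e_{k-1},e_k,t_k)$. Put $\Pi(e)=2\pi(-2e)^{-1/2}$, so that $\Pi'=P$, and define
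$$\mathcal B=\sum_{k=1}^n\big(G_k(\tht_k-\tht_{k-1})+\cS_k\big)+\sum_{k=0}^{n-1}\big(\Pi(e_k)-e_k(t_{k+1}-t_k)\big).$$

For large $\nu$, $\mathcal B$ is strictly convex in the variables $G_k,e_k$. Indeed, by \eqref{eq;conv} the entries $\partial^2_{G_k}\cS_k$ of its Hessian are at least $ch$, and $\Pi''(e_k)\ge c\Delta_k^{5/3}$. By \eqref{eq;dS} and \eqref{eq;dev}, the first derivatives of the $\cS_k$ in the energies are bounded, also for complex admissible data. So Cauchy's estimates give
$$\partial_{e_k}\partial_G\cS=O(1),\qquad \partial_{e_k}\partial_{e_l}\cS=O\big(\min(\Delta_k,\Delta_l)^{2/3}\big),$$
and these entries are dominated by the diagonal ones.

The unique minimum point is interior. For the $G_k$ this follows from \eqref{eq;conv}. For the $e_k$ it follows from $\partial_{e_k}\mathcal B=P(e_k)-(t_{k+1}-t_k)+O(1)$. Hence $\min_{G,e}\mathcal B$ is a $C^1$ function of $\boldsymbol\tht\in\Theta$ and $\mathbf t\in\prod\mathcal I_k$. We maximize
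$$\A_\nu(\boldsymbol\tht,\mathbf t)=u(\tht_0)+\min_{G,e}\mathcal B+w(\tht_n).$$

The minimum of $\Pi(e)-et$ over $e<0$ is $\psi(t)=\frac32(2\pi)^{2/3}t^{1/3}$. By \eqref{eq;conv}, uniformly,
$$\A_\nu=\A(\boldsymbol\tht;q^{t_1},\dots,q^{t_n})+\Psi+o(1),\qquad \Psi=\sum_{k=0}^{n-1}\psi(t_{k+1}-t_k).$$
Here $\A$ is defined for paths near $\Omega$ by the same formula, with the minima taken over $[0.6,1.5]$. Put $\Psi^*=\psi(\Delta_0)+(n-1)\psi(\Delta)$. Since $\psi$ is strictly concave and homogeneous, and $\ell\Delta^{-2/3}\to0$, we have:
\begin{itemize}
\item $\Psi\le\Psi^*+o(1)$ always;
\item $\Psi=\Psi^*+o(1)$ if $t_k\in\tau+(k-1)\Delta+[0,\ell]$ for every $k$;
\item $\Psi-\Psi^*\to-\infty$ if some $t_k$ with $1<k<n$ is an end point of $\mathcal I_k$.
\end{itemize}
The times in the second item suffice to approximate any point of $\Omega^n$. Therefore $\max\A_\nu=\max\A+\Psi^*+o(1)$. If $(\boldsymbol\tht,\mathbf t)$ maximizes $\A_\nu$, then $(\boldsymbol\tht;q^{t_1},\dots,q^{t_n})$ can accumulate only at maximizers of $\A$. By Step 1 and the third item, for large $\nu$ this maximizer is an interior point of $\Theta\times\prod\mathcal I_k$, and $\tht_0\to\tht^0$.

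\emph{Step 4: the maximizer is a solution.} Denote the elements along the $k$-th passage by $\tht^{(k)},G^{(k)},T^{(k)}$. By \eqref{eq;dS}, the conditions for a critical point are as follows:
\begin{itemize}
\item in $t_k$: the $k$-th passage has no jump;
\item in $G_k$: $\tht^{(k)}(a_k)=\tht_k$;
\item in $\tht_k$, $1\le k<n$: $G^{(k+1)}(a_k)=G_k$;
\item in $e_k$, $1\le k<n$: $T^{(k+1)}(a_k)=T^{(k)}(a_k)+P(e_k)$.
\end{itemize}
So the passages fit together into a solution $x_\nu$ of \eqref{eq;R} on $[a_0,\infty)$.

Since $w$ is semiconvex, maximality in $\tht_n$ shows that $w'(\tht_n)$ exists and equals $-G_n$. Thus $(\tht_n,G_n)\in V$. By \eqref{eq;ret} and the uniqueness in Lemma \ref{lem;bvp}, $x_\nu$ is good for large $\nu$.

The conditions in $\tht_0$ and $e_0$ are
$$G^{(1)}(a_0)=u'(\tht_0),\qquad T^{(1)}(a_0)=T_0+P(e_0).$$
So the state of $x_\nu$ at time $a_0$ is also described by the elements $(\tht_0,u'(\tht_0),T_0,e_0)$. The end $(a_0,e_0)$ is admissible for $s$. By Lemma \ref{lem;bvp}(a), with all data at $a_0$, the solution $x_\nu$ extends to $[s,a_0]$. By Lemma \ref{lem;bvp}(c) its state at time $s$ converges to that of the given solution. The bounds on $|x_\nu|$ follow from Lemma \ref{lem;bvp}, with $a^\nu=a_0$ and $t^\nu=t_1$.

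(b). By Proposition \ref{prop;V} and \eqref{eq;scales} there is $y_0\in V$ with $|y_0-y_B|<\beta/2$. Repeat the construction with $T_0=0$ and with two changes. We fix the positive energy $e_0=\frac12c_0(1+\Delta_0)^{-2/3}$, which is admissible, and we omit $\Pi(e_0)$ from $\mathcal B$. The term $-e_0(t_1-t_0)$ varies by $o(1)$ on $\mathcal I_1$, so the argument is unchanged. It gives a good solution on $[a_0,\infty)$ with $|x|\ge c$.

Put $t_*=a_0$ and $r=|x|$. At time $t_*$ this solution is on the incoming branch of an osculating hyperbola, with $r$ large, $G\le2$ and $E\ge c/r$. For large $r$ every solution satisfies $\ddot r\ge-r^{-2}-3C_1r^{-4}$, with a constant $C_1$. For large $\nu$ we have at time $t_*$
$$\dot r<0,\qquad \tfrac12\dot r^2-r^{-1}-C_1r^{-3}=E-\tfrac12G^2r^{-2}-C_1r^{-3}>0 .$$
These are open conditions. In backward time the quantity $\frac12\dot r^2-r^{-1}-C_1r^{-3}$ does not decrease as long as $\dot r<0$. Hence $\dot r$ stays below a negative constant, and $r$ grows at least linearly as $t\to-\infty$. The acceleration is then integrable, so $\dot x$ has a non-zero limit.
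\end{proof}

\begin{proof}[Proof of Theorem \ref{thm;main}]
We identify solutions with their states at time $t_*$. Let $\mathcal O_0$ be a closed ball around the solution of Proposition \ref{prop;step}(b), so small that all its points have the properties stated there for $t\le t_*$. We construct nested closed balls $\mathcal O_k$, each centred at a good solution with $|x|>c/2$ on $[t_*,\infty)$.

Given $\mathcal O_{k-1}$, apply Proposition \ref{prop;step}(a) to its centre. For large $\nu$, the solution $x_\nu$ lies in the interior of $\mathcal O_{k-1}$, satisfies $|x_\nu|>c/2$ on $[t_*,\infty)$, and has $a^\nu>k$. Let $\mathcal O_k\subset\mathcal O_{k-1}$ be a closed ball around $x_\nu$, so small that all its solutions exist on $[t_*,t^\nu]$ and satisfy
$$|x|>c/2\ \text{ on }[t_*,t^\nu],\qquad |x(a^\nu)|>\tfrac c2(a^\nu)^{2/3},\qquad |x(t^\nu)|<2C .$$
The $x_\nu$ converge to the centre of $\mathcal O_{k-1}$ and differ from it for large $\nu$. So at each stage there are two disjoint choices of $\mathcal O_k$, and we obtain uncountably many solutions in the intersections $\bigcap_k\mathcal O_k$.

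Each of them is defined on $\R$ and is hyperbolic in the past. It satisfies $|x|\ge c/2$, $\liminf_{t\to+\infty}|x|\le2C$ and $\limsup_{t\to+\infty}t^{-2/3}|x|>0$. Returning to the original units multiplies lengths by $g^2$. Since $g$ was any sufficiently large number, the theorem follows with $R=cg^2/2$.
\end{proof}

\section{Applications: periodic and quasi-periodic primaries}

\begin{proof}[Proof of Theorem \ref{thm;periodic}]
A solution with $q(t+T)=\ex^{i\vartheta}q(t)$ is the product of $\ex^{i\vartheta t/T}$ and a periodic function. So all the solutions listed are almost periodic in the sense of Bohr. Such a solution is bounded and is a limit motion of itself. The functions $I_q$ and $Q_q$ are almost periodic too, and hence have uniform means. Thus Assumption \ref{asm} holds for $q$, and for every bounded collision-free solution that has $q$ as a limit motion.
\end{proof}

Theorem \ref{thm;periodic} covers the following primaries, among others:
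\begin{enumerate}
\item every planar relative equilibrium, and every collision-free elliptic homographic solution, for all $N\ge2$; this includes the circular and elliptic restricted three-body problems;
\item the figure-eight of Chenciner and Montgomery \cite{CM}, and every other collision-free planar choreography;
\item every planar solution with the two reflection symmetries assumed in \cite{CY}, since the composition of two reflections is a rotation;
\item every motion on a planar KAM torus, and every collision-free solution asymptotic to one of the above.
\end{enumerate}

\end{document}
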